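# Small split primes and equidistribution of CM points and torus packets in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that, in every dimension $n\ge2$, Galois orbits of CM points equidistribute in the Siegel modular variety $\mathcal A_n$ for 100% of CM fields, counted by defining polynomial. We also prove Duke's theorem for 100% of number fields of every degree $n\ge 3$, counted in the same way, including on compact quotients. Both results follow from an equidistribution theorem for toral sets with many small split primes, combined with the Chebyshev sieve of Ellenberg, Pierce and Wood.

## 1. Introduction

### The problem and previous results

Duke [D] proved that CM points and closed geodesics equidistribute on the modular curve. There are two well-known conjectural generalizations.

**CM points.** Zhang [Z] conjectured that Galois orbits of CM points on a Shimura variety equidistribute, unless infinitely many lie in one proper special subvariety. The known cases come from forms of $\mathrm{GL}_2$. They include results for Hilbert modular and quaternionic varieties [Z, V], and for products of curves under additional hypotheses [K2]; see also [BBR]. The recent preprint [H], which I have not been able to consult, concerns Hilbert–Kuga–Sato varieties. For $\mathcal A_n$, Tsimerman [T2] proved Zariski density (the André–Oort conjecture). I know of no equidistribution theorem in $\mathcal A_n$ for generic varying CM fields, for any $n\geq2$, even under GRH.

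**Torus packets.** Packets of torus orbits attached to fields of degree $n$ are expected to equidistribute in $\mathrm{SL}_n(\mathbb Z)\backslash \mathrm{SL}_n(\mathbb R)$.

- Einsiedler, Lindenstrauss, Michel and Venkatesh [ELMV2] proved this for $n=3$, and for prime $n$ assuming subconvexity.
- Lemke Oliver, Thorner and Zaman [LTZ] proved it unconditionally for almost all totally real fields of prime degree.
- These proofs use Eisenstein series. On compact quotients of higher rank, the known results are entropy lower bounds [ELMV1, K1], which fall short of equidistribution.

### Results

A CM field of degree $2n$ is *Weyl* if its Galois closure has the generic group $\{\pm1\}^n\rtimes S_n$. A point $x\in\mathcal A_n$ is a *Weyl CM point* if $\mathrm{End}(x)\otimes\mathbb Q$ is such a field.

To define packets, fix a central simple $\mathbb Q$-algebra $\mathsf M$ with $\mathsf M\otimes\mathbb R=M_n(\mathbb R)$, and a maximal order $\mathcal M$ with norm-one group $\mathcal M^1$. Let $K\subset \mathsf M$ be a field of degree $n$ with norm-one torus $T$. Choose $g_\infty\in \mathrm{SL}_n(\mathbb R)$ so that $g_\infty^{-1}Kg_\infty$ consists of normal matrices. The image of Haar measure on $T(\mathbb Q)\backslash T(\mathbb A)g_\infty$ in $\mathcal M^1\backslash \mathrm{SL}_n(\mathbb R)$ is a *packet with order* $\mathcal O=K\cap\mathcal M$.

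For $\mathsf M=M_n(\mathbb Q)$, the usual measure attached to the class group of $\mathcal O$ is an average of such packets. For a division algebra the quotient is compact.

Order monic integer polynomials $f=t^n+c_1t^{n-1}+\dots+c_n$ by $\max_j|c_j|^{1/j}$.

**Theorem A.**

1. *Let $n\ge2$. Among the $f$ with $n$ distinct negative real roots, there is a subset of density one along which the following holds. For any choice of $x_f\in\mathcal A_n(\overline{\mathbb Q})$ with $\mathrm{End}(x_f)\supseteq\mathbb Z[t]/f(t^2)$, the Galois orbits of $x_f$ equidistribute in $\mathcal A_n(\mathbb C)$.*
2. *Let $n\geq3$. Among the $f$ of any given signature, there is a subset of density one along which all packets whose order contains $\mathbb Z[t]/f$ equidistribute in $\mathcal M^1\backslash \mathrm{SL}_n(\mathbb R)$.*
3. *The same holds for the maximal orders of cubic fields, of non-$D_4$ quartic fields, and of quintic fields, ordered by discriminant.*

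Points $x_f$ exist for every irreducible $f$ in (1). Indeed, if $\theta$ is a root of $P(t)=f(t^2)$, then $\mathrm{Tr}(x\bar y/P'(\theta))$ is a unimodular alternating form on $\mathbb Z[\theta]$, and it is a Riemann form for a suitable CM type.

Theorem A comes from criteria for individual sequences. Call a set of primes **$(A,D)$-rich** if it contains primes $p_1<\dots<p_J$ with
$$J\ge(\log D)^3,\qquad p_j\le (j+1)^A\quad(1\le j\le J).$$
Say that $p$ *splits in an order* $\mathcal O$ if $\mathcal O\otimes\mathbb Z_p$ is a product of copies of $\mathbb Z_p$. Call $\mathcal O$ **$A$-rich** if its set of split primes is $(A,|\mathrm{disc}\,\mathcal O|)$-rich.

**Theorem B.** *Fix $n\ge2$ and $A$. Let $x_i\in\mathcal A_n$ be Weyl CM points with $A$-rich endomorphism rings $\mathcal O_i$. Suppose that the real suborders satisfy $\mathrm{disc}\,\mathcal O_i^+\to\infty$. Then the Galois orbits of the $x_i$ equidistribute.*

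**Theorem C.** *Fix $n\geq3$ and $A$. A sequence of packets with $A$-rich orders $\mathcal O_i\subset K_i$ equidistributes if $\min_F|\mathrm{disc}(\mathcal O_i\cap F)|\to\infty$, where $F$ runs over the subfields $\mathbb Q\ne F\subseteq K_i$.*

The discriminant conditions exclude trapping in a fixed Hilbert modular subvariety or intermediate orbit. Both theorems follow from Theorem 1 below, which covers every simply connected absolutely almost simple group of rank at least two.

The full conjectures remain open. We need richness, we treat only Weyl CM points, and we obtain no rate. Where Theorem A overlaps [ELMV2] or [LTZ], those papers have no exceptional set or a much smaller one.

### Method and credit

Ellenberg, Pierce and Wood [EPW] bound torsion in class groups in two steps. Small split primes repel one another, because a coincidence would produce an algebraic number of impossibly small height [EV]. A second-moment sieve then shows that almost all fields have many such primes.

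We apply this strategy to translates of subsets of a packet. The main new ingredients are two inductions on the size of the primes (§§3–4). They connect primes of bounded size, which the limit measure sees, to primes of size a power of $\log D$, where trivial height bounds suffice.

The height function in §3 is adapted from Eskin–Margulis–Mozes [EMM]. The idea of extracting entropy from many Hecke translates is due to Bourgain–Lindenstrauss [BL]; see also [L1, SV]. Small split primes were used for sparse equidistribution in rank one in [V], and to remove GRH from a problem on CM points in [T1]. The deep external input is the measure rigidity theorem of Einsiedler–Lindenstrauss [EL], stated in §6.

## 2. The general theorem

Let $G$ be a simply connected, absolutely almost simple $\mathbb Q$-group of absolute rank at least 2. Write $\mathfrak g$ for its Lie algebra, $N=\dim G$, and $X=G(\mathbb Q)\backslash G(\mathbb A)$.

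Fix a basis of $\mathfrak g$ with integer structure constants. At each place $w$ it defines norms $\|\cdot\|_w$ on $\bigwedge^d\mathfrak g$ and $\mathrm{End}\,\mathfrak g$: the maximum norm for finite $w$, and the Euclidean norm at infinity. Fix a large $p_0$ so that $G$ has a semisimple model $\mathcal G$ at the primes $p>p_0$, with this basis as a basis of its Lie algebra. Put $U_p=\mathcal G(\mathbb Z_p)$.

For a vector $\xi$ in one of these representations, let $\xi^g$ be the result of applying $g^{-1}$. For rational $\xi$ and $g\in G(\mathbb A)$, put
$$|\xi|_g=\prod_w\|\xi^g\|_w,\qquad h_g(\xi)=\prod_w\max(1,\|\xi^g\|_w),\qquad h=h_1 .$$
If $g$ lies in a relatively compact set $\Omega$, then $g_p\in U_p$ for all large $p$, uniformly in $g$, and
$$h_g(\xi)\asymp_\Omega h(\xi),\qquad |\xi|_g\gg_\Omega1\quad(\xi\ne0).\tag{1}$$
The second estimate is the product formula.

For a rational subspace $W\subseteq\mathfrak g$, put $H_g(W)=|u_W|_g$, where $u_W$ spans $\det W$. This is the covolume of $W\cap\Lambda_g$, where
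$$\Lambda_g=\{Z\in\mathfrak g:\|Z^g\|_p\le1\text{ for all primes }p\}$$
carries the length $\|Z^g\|_\infty$. We have $H_g(0)=H_g(\mathfrak g)=1$ and the standard inequality
$$H_g(W\cap W')H_g(W+W')\le H_g(W)H_g(W').\tag{2}$$
By Mahler's criterion, $\mathrm{ht}([g])=\max_WH_g(W)^{-1}$ is a proper function on $X$.

A *toral set* is a compact set $Y=[T(\mathbb A)g]\subset X$, where $T$ is a maximal torus defined and anisotropic over $\mathbb Q$. Put $\mathrm{disc}\,Y=H_g(\mathfrak t)$. A prime $p>p_0$ is *split for $Y$* if $g_p^{-1}Tg_p$ extends to a split maximal torus of $\mathcal G_{\mathbb Z_p}$.

Any representative of any point of $Y$ can serve as $g$, after replacing $T$ by a $G(\mathbb Q)$-conjugate. This changes neither the discriminant nor the tori $g_p^{-1}Tg_p$.

A sequence $Y_i=[T_i(\mathbb A)g_i]$ is *strict* if, for every proper connected reductive $\mathbb Q$-subgroup $L$ and compact $\Omega\subset G(\mathbb A)$, only finitely many $i$ admit $\gamma\in G(\mathbb Q)$ with
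$$\gamma T_i\gamma^{-1}\subseteq L,\qquad \gamma T_i(\mathbb A)g_i\cap\Omega\neq\emptyset.\tag{3}$$
Strictness is necessary for equidistribution, since (3) puts $Y_i$ inside $[L(\mathbb A)]\omega_i$ for some $\omega_i\in\Omega$.

**Theorem 1.** *Let $Y_i$ be a strict sequence, and let $D_i\geq \mathrm{disc}\,Y_i$ tend to infinity. Fix $A$, and let $\mathcal P_i$ be an $(A,D_i)$-rich set of split primes for $Y_i$. Let $\mu_i$ be any probability measure on $Y_i$ invariant under $g_{i,p}^{-1}T_i(\mathbb Q_p)g_{i,p}$ for all $p\in\mathcal P_i$. Then $\mu_i$ converges to the invariant probability measure on $X$.*

The measure $\mu_i$ may live on a small part of $Y_i$. This is what allows us to treat Galois orbits.

### Normalizations

Let $G_0$ be the Chevalley group of the same type as $G$, with split torus $S$, roots $\Phi$, and Lie algebra $\mathfrak g_0=\mathfrak s\oplus\bigoplus_{\alpha\in\Phi}\mathfrak g_\alpha$. Whenever $\mathcal G_{\mathbb Z_p}$ is split, fix an identification of it with $G_0$. Take $p_0$ large enough that the roots span the dual of $\mathfrak s\otimes\mathbb F_p$ for $p>p_0$.

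Split maximal tori over $\mathbb Z_p$ are $U_p$-conjugate. Translating $\mu_i$ by elements of the compact group $\prod_{p>p_0}U_p$ affects neither the hypotheses nor the conclusion. So we may assume $g_{i,p}^{-1}T_ig_{i,p}=S$ for $p\in\mathcal P_i$.

It suffices to find, in every subsequence, a further subsequence with the right limit. We may therefore assume that each $p_j$ is eventually independent of $i$, and that $v=p_1$ is constant. We often drop the index $i$.

Fix a cocharacter $\lambda$ of $S$ that is orthogonal to no nonzero weight of any $\bigwedge^d\mathfrak g_0$ or of $\mathrm{End}\,\mathfrak g_0$. Put
$$a_p=\lambda(p)\in G(\mathbb Q_p),\qquad \mathcal Q_k=\{p_{k+1},\dots,p_{2k}\}\quad(3\le k\le J/2).$$
Every $p\in \mathcal Q_k$ satisfies $k<p\le k^{2A}$. Fix $b=b(G,A)\ge1$ so that, for these $p$, the elements $a_p^{\pm1},a_p^{\pm2}$ have operator norm at most $k^b$ in all our representations. Constants depend only on $G$ and $A$ unless indicated otherwise.

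### Two lemmas

Call $u\in\bigwedge^d\mathfrak g$ *null* if all homogeneous $G$-invariant polynomials of positive degree vanish on it. The product formula, applied to finitely many generating invariants, shows that $u_W$ is null whenever $H_g(W)$ is smaller than a fixed positive constant.

**Lemma 2.** *For $p_0$ large enough, the following holds for $p>p_0$. If $u\in\bigwedge^d\mathfrak g_0\otimes\mathbb Q_p$ is null and $\|u^{a_p^2}\|_p=\|u\|_p$, then $\|u^{a_p}\|_p\le\|u\|_p/p$.*

*Proof.* In characteristic zero, a vector fixed by $S$ has closed orbit, by the Kempf–Ness criterion. Hence there are finitely many homogeneous invariants $F$ of positive degree, with integer coefficients, that have no common nontrivial zero on the zero weight space. By the Nullstellensatz this remains true modulo all large $p$.

Normalize $\|u\|_p=1$ and write $u=\sum u_j$ with $u_j^{a_p}=p^{-j}u_j$. The hypothesis gives $\|u_j\|_p\le p^{-2j}$ for $j>0$. So only indices $j\le0$ survive modulo $p$.

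Every monomial of $F$ has total weight zero, so $F(u_0)\equiv F(u)=0\pmod p$. By the choice of $\lambda$, the vector $u_0$ has $S$-weight zero, and therefore $u_0\equiv0\pmod p$. Thus $p^j\|u_j\|_p\le1/p$ for every $j$. ∎

**Lemma 3.** *Let $Y=[T(\mathbb A)g]$ and $D\ge\max(2,\mathrm{disc}\,Y)$. Then $\mathfrak t$ is spanned by vectors of $\Lambda_g$ of length $O(D)$, and $\mathrm{ht}\le D^{O(1)}$ on $Y$.*

*Proof.* For $Z\in\Lambda_g$, the map $\mathrm{ad}\,Z$ preserves $\Lambda_g$ and has operator norm $O(\|Z^g\|_\infty)$. Choose $c>0$ small. Any nonempty product of such maps, with each $Z$ of length less than $c$, has integer trace of absolute value less than 1, hence trace zero. So the lattice vectors of length less than $c$ generate a Lie algebra consisting of nilpotent elements.

In particular, $\mathfrak t\cap\Lambda_g$ has no nonzero vector shorter than $c$. Its covolume is at most $D$, so Minkowski's second theorem gives the first claim.

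Suppose $0\ne Z\in\Lambda_g$ has length less than $D^{-C}$, with $C$ large. By the first claim, the smallest $\mathrm{ad}\,\mathfrak t$-stable subspace containing $Z$ is spanned by lattice vectors shorter than $c$. It therefore generates a nonzero $T$-stable rational subalgebra $\mathfrak n$ of nilpotent elements.

The solvable algebra $\mathfrak t+\mathfrak n$ lies in a Borel subalgebra over $\overline{\mathbb Q}$. So $T$ acts on $\det\mathfrak n$ by a nonempty sum of positive roots. This is a nontrivial rational character, contradicting anisotropy.

Minkowski's first theorem now gives $\mathrm{ht}([g])\le D^{O(1)}$. Any point of $Y$ can serve as $[g]$. ∎

## 3. No escape of mass

**Proposition 4.** *There is $s>0$ with $\sup_i\int\mathrm{ht}^s\,d\mu_i<\infty$.*

Write $\mu=\mu_i$ and $s_0=1/(2b)$. The next lemma turns a weak moment bound into a much stronger one, at a small cost in the exponent.

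**Lemma 5.** *There is $k_*$ with the following property. Suppose $k_*\le k\le J/2$ and $s_0/2\le s'<s\le s_0$, where $s'=s-(\log k)^{-1/2}$. Then*
$$\int\mathrm{ht}^s\,d\mu\le e^{\lfloor\sqrt k\rfloor}\quad\Longrightarrow\quad\int\mathrm{ht}^{s'}d\mu\le k^{N^2+3}.$$

*Proof.* Let $\mathbb E$ denote the average over $p\in\mathcal Q_k$. For $x=[g]$, a rational subspace $W$, and $j\in\{1,2\}$, put
$$\psi_{p,j}=H_g(W)/H_{ga_p^j}(W)\in p^{\mathbb Z}\cap[k^{-b},k^b].$$
Call $W$ *bad* if $\mathbb E\,\psi_{p,j}^s>4$ for $j=1$ or $j=2$. Let $\beta(x)$ be the maximum of $H_g(W)^{-1}$ over bad $W$, or $0$ if there are none.

*Step 1: bad subspaces.* Put $r=\lfloor\sqrt k\rfloor$. Suppose $W$ is bad for $j$. Since $\psi_{p,j}^s\le\sqrt k$, summing over ordered $r$-tuples of distinct primes of $\mathcal Q_k$ gives
$$\sum_{q_1,\dots,q_r}\prod_l\psi_{q_l,j}^s\ge(4k-r\sqrt k)^r\ge(3k)^r.$$
Changes of height at distinct primes multiply. Hence
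$$(3k)^r\beta(x)^s\le\sum_{j=1,2}\ \sum_{q_1,\dots,q_r}\mathrm{ht}\big(x\,a_{q_1}^j\cdots a_{q_r}^j\big)^s .$$
Integrating and using invariance gives $\int\beta^s\,d\mu\le2(e/3)^r\le2$. Thus $\int\beta^{s'}d\mu\le3$.

*Step 2: contraction.* Suppose $W$ is not bad and $u_W$ is null. Divide the primes into three classes.

- Those with $\psi_{p,2}<1$ contribute at most $k^{-s'}$ to $\mathbb E\,\psi_{p,2}^{s'}$.
- Those with $\psi_{p,2}>1$ have $\psi_{p,2}>k$, and contribute at most $4k^{s'-s}$.
- Those with $\psi_{p,2}=1$ have $\psi_{p,1}>k$ by Lemma 2. Their proportion is at most $4k^{-s}$.

For large $k_*$ we obtain
$$\mathbb E\,\psi_{p,2}^{s'}\le k^{-s'}+4e^{-\sqrt{\log k}}+4k^{-s}\le\frac1{2N}.\tag{4}$$

*Step 3: combining subspaces.* With $d=\dim W$, put
$$\phi_g(W)=k^{-3bd(N-d)}H_g(W)^{-1},\qquad \phi(x)=\max_W\phi_g(W).$$
We claim that
$$\mathbb E\,\phi(xa_p^2)^{s'}\le\tfrac12\phi(x)^{s'}+\sqrt k\,\beta(x)^{s'}+k^2.\tag{5}$$
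If $\phi(x)\le k^{3b}$, the left side is at most $k^{4bs'}\le k^2$.

Otherwise let $\mathcal W=\{W:\phi_g(W)\ge k^{-2b}\phi(x)\}$. The maximum defining each $\phi(xa_p^2)$ is attained in $\mathcal W$. If two distinct $W,W'\in\mathcal W$ had the same dimension, (2) would give
$$\phi_g(W\cap W')\,\phi_g(W+W')\ge k^{6b}\phi_g(W)\phi_g(W')>\phi(x)^2,$$
which is impossible. So $|\mathcal W|\le N$.

Each $W\in\mathcal W$ has $H_g(W)<k^{-b}$, so $u_W$ is null. Apply (4) to the members that are not bad, and the bound $\phi_{ga_p^2}(W)\le k^b\beta(x)$ to the others. This proves (5).

The function $\phi$ is bounded on $Y$. Integrating (5) therefore gives $\int\phi^{s'}d\mu\le8k^2$. Since $\mathrm{ht}^{s'}\le k^{N^2}\phi^{s'}$, the lemma follows. ∎

*Proof of Proposition 4.* We may assume $D$ is large. Put $k_0=\lfloor J/2\rfloor$ and $k_{l+1}=\lceil\sqrt{k_l}\rceil$, stopping at the first term that is at most $k_*^2$. All terms are at least $k_*$. For $k_*$ large enough,
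$$\sum_l(\log k_l)^{-1/2}\le s_0/2,\qquad k_l^{N^2+3}\le e^{\lfloor\sqrt{k_{l+1}}\rfloor}.$$
The first inequality holds because $\log k_l$ decreases geometrically.

Since $J\geq(\log D)^3$, Lemma 3 gives the hypothesis of Lemma 5 for $k=k_0$ and $s=s_0$. Applying Lemma 5 successively gives $\int\mathrm{ht}^{s_0/2}d\mu\le k_*^{2(N^2+3)}$. ∎

## 4. No concentration near subgroups

Let $\mathfrak l$ be the Lie algebra of a proper reductive $\mathbb Q$-subgroup of maximal rank. It is its own normalizer, and the Killing form is nondegenerate on it. Call the orthogonal projection $\pi\in\mathrm{End}\,\mathfrak g$ onto such an $\mathfrak l$ *admissible*.

Let $\Pi\subset\mathrm{End}\,\mathfrak g_0$ be the set of the $M=2^{|\Phi|}$ projections that equal $1$ on $\mathfrak s$ and equal $0$ or $1$ on each root space. Say that $(g,\xi)$ is *aligned mod $p^m$* if $\|\xi^g-\pi_0\|_p\le p^{-m}$ for some $\pi_0\in\Pi$.

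Fix an open relatively compact $\Omega\subset G(\mathbb A)$. Define the open set
$$E(B,m)=\{[g]:g\in\Omega,\ (g,\pi)\text{ is aligned mod }v^m\text{ for some admissible }\pi\text{ with }h(\pi)\le B\}.$$

**Proposition 6.** *There is $C_2=C_2(G,A)$ such that, for $B$ large in terms of $\Omega$ and $v^m\ge B^{C_2}$,*
$$\limsup_i\mu_i(E(B,m))\le C_2B^{-1/2}.$$

We will show that alignment spreads from one block of primes to the next, outside a small set. In the end it holds at so many primes that it must be exact.

**Lemma 7.** *There is $C_1\geq1$ with the following property. Let $B$ be large, $g\in\Omega$, and $\pi$ admissible with $h(\pi)\le B$. Suppose $p\in\mathcal P$ exceeds $B^{C_1}$ and $(g,\pi)$ is not aligned mod $p$. Then $\|\pi^{ga_p^\sigma}\|_p\geq p$ for some $\sigma\in\{\pm1\}$.*

*Proof.* The linear map $Z\mapsto(1-\pi)(\mathrm{ad}\,Z)\pi$ has kernel $\mathfrak l$. Its minors have height $B^{O(1)}$. For large $C_1$, the projection $\pi$ is $p$-integral and this map keeps its rank modulo $p$. So the image of $\pi$ modulo $p$ is its own normalizer. The same holds for $\pi^g$, since $g_p\in U_p$.

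Suppose both $\pi^{ga_p^{\pm1}}$ are $p$-integral. Then every component of $\pi^g$ of nonzero weight vanishes modulo $p$. The reduction of $\pi^g$ thus preserves $\mathfrak s$ and each root space. Its image is normalized by $\mathfrak s$, hence contains $\mathfrak s$. So $(g,\pi)$ is aligned mod $p$, a contradiction. ∎

*Proof of Proposition 6.* Put $k_l=2^l\lceil B^{C_1}\rceil$ for those $l\geq0$ with $2k_l\le J$. Consider the following conditions on a pair $(g,\xi)$:

- $(\mathrm C_{-1})$: it is aligned mod $v^m$.
- $(\mathrm C_l)$, for $l\ge0$: it is aligned mod $p$ for all but at most $\sqrt{k_l}$ primes $p\in\mathcal Q_{k_l}$.

These conditions involve pairwise disjoint sets of primes. Let $E_l$ be the set of $[g]$, $g\in\Omega$, for which $(g,\pi)$ satisfies $(\mathrm C_l)$ for some admissible $\pi$ with $h(\pi)\le B$. Thus $E_{-1}=E(B,m)$.

*Step 1: we show that*
$$\mu_i(E_{l-1}\setminus E_l)\le2M(b+2)\,k_l^{-1/2}.\tag{6}$$
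Write $k=k_l$. For $p\in\mathcal Q_k$ and $\sigma=\pm1$, let $F_{p,\sigma}$ be the set of points of $E_{l-1}$ having a witness $(g,\pi)$ with $\|\pi^{ga_p^\sigma}\|_p\ge p$. By Lemma 7, each point of $E_{l-1}\setminus E_l$ lies in more than $\sqrt k$ of these sets. By invariance of $\mu_i$, it suffices to show that no point $z$ lies in more than $2M(b+2)$ of the translates $F_{p,\sigma}a_p^\sigma$.

Suppose $z$ lies in one of them, and choose a representative $g'\in\Omega a_p^\sigma$. Let $\mathcal R$ be the set of rational $\xi\in\mathrm{End}\,\mathfrak g$ such that $h_{g'}(\xi)\le k^{b+2}$ and $(g',\xi)$ satisfies $(\mathrm C_{l-1})$.

Suppose $\xi\ne\xi'$ lie in $\mathcal R$ and $\xi^{g'}\equiv\xi'^{g'}$ modulo an integer $Q$, at the primes dividing $Q$. By (1),
$$k^{-b-1}\le|\xi-\xi'|_{g'}\le2k^{2b+4}/Q,$$
so $Q\le k^{3b+6}$. This forces $|\mathcal R|\le M$, as follows.

- If $l=0$, choose $C_2$ so that $v^m>k^{3b+6}$. Distinct elements of $\mathcal R$ must then be aligned with distinct elements of $\Pi$.
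- If $l\ge1$, any $M+1$ elements of $\mathcal R$ are simultaneously aligned at $k/4$ or more primes. At each such prime two of them are congruent. So some pair is congruent modulo an integer $Q\geq 2^{k/(4(M+1)^2)}$, which is too large.

Now let $z\in F_{q,\tau}a_q^\tau$, with witness $(g,\pi)$. Then $g'=\gamma ga_q^\tau$ for some $\gamma\in G(\mathbb Q)$. The element $\xi=\pi^{\gamma^{-1}}$ satisfies $\xi^{g'}=\pi^{ga_q^\tau}$. Hence $\xi\in\mathcal R$ and $\|\xi^{g'}\|_q>k$. For a given $\xi\in\mathcal R$, the height bound allows at most $b+2$ such $q$. This proves (6).

*Step 2: for the last index $l$ and large $i$, the set $E_l$ misses $Y_i$.* Here $k_l>J/4$. Suppose $[g]\in Y_i\cap E_l$ has witness $(g,\pi)$. Write $Y_i=[T'(\mathbb A)g]$ with $T'$ rationally conjugate to $T_i$.

By Lemma 3, $\mathfrak t'$ is spanned by vectors $Z\in\Lambda_g$ of length $O(D)$. At each $p\in\mathcal P$, the vector $Z^g$ lies in $\mathfrak s\otimes\mathbb Z_p$. So $((1-\pi)Z)^g$ vanishes modulo at least $J/8$ primes, and
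$$|(1-\pi)Z|_g\ll_\Omega BD\,2^{-J/8}\longrightarrow0 .$$
By (1), $(1-\pi)Z=0$ for large $i$. Thus $\mathfrak t'$ lies in the image of $\pi$. Only finitely many $\pi$ have $h(\pi)\le B$, so strictness allows this for only finitely many $i$.

Summing (6) over $l$ completes the proof. ∎

## 5. Positive entropy

Pass to a subsequence with $\mu_i\to\mu$. By Proposition 4, $\mu$ is a probability measure. It is invariant under $S(\mathbb Q_{p_j})$ for every $j\ge1$. Since $E(B,m)$ is open,
$$\mu(E(B,m))\le C_2B^{-1/2}\qquad(B\text{ large},\ v^m\ge B^{C_2}).\tag{7}$$

Fix a compact open subgroup $U'$ of the finite adelic points of $G$ away from $v$. By strong approximation,
$$X'=X/U'=\Gamma\backslash\big(G(\mathbb R)\times G(\mathbb Q_v)\big),\qquad\Gamma=G(\mathbb Q)\cap U'.$$
Put $a=a_v$. Let $\mu=\int\mu^x\,d\mu(x)$ be the ergodic decomposition under $S(\mathbb Q_v)$. Let $e(x)$ be the entropy of $a$ for the image of $\mu^x$ on $X'$.

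**Proposition 8.** *We have $e(x)>0$ almost everywhere.*

We first prove a covering lemma of a standard kind. Put $\mathcal B_m=\bigcap_{|j|\le m}a^jU_va^{-j}$, and fix a compact identity neighbourhood $V_0\subset G(\mathbb R)$.

**Lemma 9.** *Let $\nu$ be an $a$-invariant probability measure on $X'$ of entropy zero, and let $\delta>0$. For large $m$, some set of measure at least $0.9$ splits into at most $e^{\delta m}$ classes, such that any $y,y'$ in one class satisfy $y'\in y(V_0\times\mathcal B_m)$.*

*Proof.* Let $\theta>0$ be small, and choose a compact $\mathcal K\subset X'$ with $\nu(\mathcal K)>1-\theta$. Choose an identity neighbourhood $V$ with $V^{-1}V\subset V_0$ such that, for all $y\in\mathcal K$, the map $u\mapsto yu$ is injective on
$$V^{-1}V\times(U_v\cup a^{-1}U_va).$$
This is possible because $\Gamma$ is discrete and embeds in $G(\mathbb R)$.

Partition $\mathcal K$ into finitely many Borel cells, in each of which any two points differ by an element of $V\times U_v$. Add $X'\setminus\mathcal K$ as a further cell, and refine this partition over the times $-m,\dots,m$. The refinement has entropy $o(m)$, so at most $e^{\theta m}$ of its atoms carry measure $1-o(1)$.

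Keep those atoms that lie in $\mathcal K$ at time $-m$ and lie outside $\mathcal K$ at no more than $\sqrt\theta(2m+1)$ times. They carry measure at least $1-\theta-\sqrt\theta-o(1)$.

In such an atom, fix $y_0$ and write each point as $y_0u$ with $u\in V\times a^{-m}U_va^m$. At time $l$, classify the points by the left coset of $u_v$ modulo $\bigcap_{-m\le j\le l}a^jU_va^{-j}$. At time $-m$ there is one class. Each step splits a class into at most $I=[U_v:U_v\cap aU_va^{-1}]$ parts.

No splitting occurs if the atom lies in $\mathcal K$ at the new time. Indeed, two points of a class then have one displacement in $V^{-1}V\times a^{-1}U_va$ and another in $V\times U_v$, and these agree by injectivity.

The total number of classes is at most $e^{\theta m}I^{\sqrt\theta(2m+1)}$. For small $\theta$ this is at most $e^{\delta m}$. ∎

*Proof of Proposition 8.* Finite-to-one factor maps preserve entropy, so $e(x)$ does not depend on $U'$. For $p=p_j\ne v$, translation by $a_p$ preserves $\mu$ and commutes with $S(\mathbb Q_v)$. Hence $e(xa_p)=e(x)$ almost everywhere.

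Suppose $\eta=\mu(\{e=0\})>0$, and let $\nu$ be the normalized restriction of $\mu$ to this set. Then $\nu$ is invariant under every $a_{p_j}$, and its image on $X'$ has entropy zero. Choose $\Omega$ with $\nu([\Omega])\ge0.9$.

Apply Lemma 9 with $m$ large, and put $k=\lceil3e^{\delta m}\rceil$. We take $\delta=\delta(G,A)$ so small that each of the finitely many fixed powers of $k$ below is at most $v^{m/(2N)}$.

*Step 1: a rational element of small height.* By invariance and Markov's inequality, there is a set of $x=[g]$, $g\in\Omega$, of $\nu$-measure at least $0.7$, for which at least half the points $xa_p$ ($p\in\mathcal Q_k$) project into the set of Lemma 9. Two of them, $xa_p$ and $xa_q$ with $p\neq q$, fall in the same class. Thus
$$\gamma=g\,a_p\,u\,a_q^{-1}g^{-1}\in G(\mathbb Q)\quad\text{for some }u\in V_0\times\mathcal B_m\times U'.$$
Put $\rho=\mathrm{Ad}\,\gamma$. Then $h(\rho)\le k^{2b+1}$. Also $\rho\ne1$, because $\rho^g$ is not integral at $p$.

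*Step 2: its shape at $v$.* At $v$ we have $\rho^g=\mathrm{Ad}\,u_v$. Since $u_v\in\mathcal B_m$, its components of nonzero weight vanish mod $v^m$. So modulo $v^m$ it is a Lie algebra automorphism preserving $\mathfrak s$ and each root space. Such an automorphism preserves every root as a function on $\mathfrak s$, and so fixes $\mathfrak s$ pointwise.

Therefore $\rho^g\equiv\Delta\pmod{v^m}$, where $\Delta$ is the identity on $\mathfrak s$ and a scalar $c_\alpha\in\mathbb Z_v^\times$ on each $\mathfrak g_\alpha$.

If $\rho$ were unipotent, then $(c_\alpha-1)^N\equiv0\pmod{v^m}$ for all $\alpha$. This would give $|\rho-1|_g\ll_\Omega k^{2b+1}v^{-m/N}$, contradicting (1). So the semisimple part of $\gamma$ is not central, and its centralizer is a proper reductive subgroup of maximal rank. The corresponding admissible projection $\pi$ is the spectral projection of $\rho$ for the eigenvalue $1$.

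*Step 3: this projection is aligned.* Write the characteristic polynomial of $\rho$ as $(t-1)^r\chi(t)$ with $\chi(1)\ne0$. Then $\pi=F(\rho)$, where
$$F(t)=1-\big(1-\chi(t)/\chi(1)\big)^r,\qquad F(1)=1.$$
For some $C=C(G,A)$, the projection $\pi$ and the coefficients of $F$ and $F^2-F$ have height at most $k^C$. Hence
$$\|\pi^g-F(\Delta)\|_v\le k^Cv^{-m},\qquad\|F(\Delta)^2-F(\Delta)\|_v\le k^Cv^{-m}.$$
So each $F(c_\alpha)$ is within $k^Cv^{-m}$ of $0$ or $1$. It follows that $x\in E(k^C,\lfloor m/2\rfloor)$.

Now (7) gives $0.7\eta\le C_2k^{-C/2}$, which is false for large $m$. ∎

## 6. Proof of Theorem 1

We use the following case of the main result of [EL], in the form stated in [L2, Theorem 2.4].

**Theorem (Einsiedler–Lindenstrauss).** *Let $\nu$ be an $S(\mathbb Q_v)$-invariant ergodic probability measure on $X'$. Suppose that some element of $S(\mathbb Q_v)$ has positive entropy. Suppose also that $\nu([L(\mathbb R\times\mathbb Q_v)g])=0$ for every proper reductive $\mathbb Q$-subgroup $L$ and every $g$. Then $\nu$ is the invariant probability measure on $X'$.*

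Its standing hypotheses hold here. The torus is maximal split in the local factor $G(\mathbb Q_v)$ and has rank at least 2. The group $G(\mathbb Q_v)$ is generated by unipotent one-parameter subgroups, and it acts ergodically on $X'$ by strong approximation.

Let $\mathcal Z\subset X$ be the set of $[g]$ such that the $v$-component of $\pi^g$ lies in $\Pi$ for some admissible $\pi$. It is $U'$-invariant. The part with $g\in\Omega$ and $h(\pi)\le B$ lies in $E(B,m)$ for every $m$, and increases with $B$. So (7) gives $\mu(\mathcal Z)=0$.

Let $\nu$ be the image on $X'$ of an ergodic component that has positive entropy and gives $\mathcal Z$ measure zero. Almost every component qualifies. Suppose that $O=[L(\mathbb R\times\mathbb Q_v)g]$ has $\nu(O)>0$.

The function $s\mapsto\nu(O\cap Os^{-1})$ on $S(\mathbb Q_v)$ is continuous and positive at $1$. By Fubini, some point of $O$, which we may take to be $[g]$, satisfies $[gs]\in O$ for a set of $s$ of positive Haar measure. Since $\Gamma$ is countable, a positive-measure set of these $s$ has $gsg^{-1}$ in a single coset $\gamma L(\mathbb R\times\mathbb Q_v)$.

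Taking quotients, we see that $g_v^{-1}L(\mathbb Q_v)g_v$ contains an open subgroup of $S(\mathbb Q_v)$. So $L$ has maximal rank, and $\mathrm{Lie}(g_v^{-1}Lg_v)$ is a sum of $\mathfrak s$ and root spaces. Hence $O\subseteq\mathcal Z/U'$, a contradiction.

The rigidity theorem now shows that $\mu$ projects to the invariant measure on $X/U'$. Since $U'$ is arbitrary, Theorem 1 follows. ∎

## 7. Proofs of Theorems B and C

In both cases we will check that $\mathrm{disc}\,Y\ll|\mathrm{disc}\,\mathcal O|^{1/2}$, and that primes $p>p_0$ which split in $\mathcal O$ are split for $Y$. Take $D$ to be a constant multiple of $|\mathrm{disc}\,\mathcal O|^{1/2}$. After discarding the primes up to $p_0$ and enlarging $A$, richness of $\mathcal O$ then gives the richness needed in Theorem 1.

### Theorem C

Take $G=\mathrm{SL}_1(\mathsf M)$ and $Y=[T(\mathbb A)g_\infty]$.

*Discriminant.* The matrices $g_\infty^{-1}Zg_\infty$, for $Z\in K$, are normal. Their Frobenius norm is therefore the norm of the Minkowski embedding of $Z$. So $\mathrm{disc}\,Y$ is comparable to the covolume of the trace-zero part of $\mathcal O$, which is $\asymp|\mathrm{disc}\,\mathcal O|^{1/2}$.

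*Split primes.* If $p>p_0$ splits in $\mathcal O$, the idempotents of $\mathcal O\otimes\mathbb Z_p\subset M_n(\mathbb Z_p)$ decompose $\mathbb Z_p^n$ into lines. So $p$ is split for $Y$.

*Strictness.* Suppose (3) holds for infinitely many $i$, and let $\omega_i$ lie in the intersection there. Over $\overline{\mathbb Q}$, the group $L$ is block diagonal with at least two blocks. Its commutant $F$ in $\mathsf M$ is therefore a field with $\mathbb Q\ne F\subseteq\gamma K_i\gamma^{-1}$. The order
$$F\cap\gamma\mathcal O_i\gamma^{-1}=F\cap\omega_{i,f}\widehat{\mathcal M}\,\omega_{i,f}^{-1}$$
takes finitely many values, because $\Omega$ is compact. This contradicts the hypothesis.

Theorem 1 now applies. ∎

### Theorem B

Take $G=\mathrm{Sp}_{2n}$. Let $\mathsf J$ be the standard complex structure on $\mathbb R^{2n}$. Send $[g]\in X$ to the principally polarized abelian variety with lattice $\mathbb Q^{2n}\cap g_f\widehat{\mathbb Z}^{2n}$ and complex structure $g_\infty\mathsf Jg_\infty^{-1}$. This map $X\to\mathcal A_n(\mathbb C)$ carries the invariant measure to the invariant measure.

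Let $x$ be a Weyl CM point with endomorphism ring $\mathcal O\subset K$. A symplectic basis of its homology gives an embedding $K\subset M_{2n}(\mathbb Q)$ and a point $g_\infty$ above $x$. Put $T=\{t:t\bar t=1\}$ and $Y=[T(\mathbb A)g_\infty]$.

*Discriminant.* The algebra $g_\infty^{-1}\mathfrak tg_\infty$ commutes with $\mathsf J$, so it consists of skew-symmetric matrices. Hence $\mathrm{disc}\,Y$ is comparable to the Minkowski covolume of $\mathcal O^-=\{z\in\mathcal O:\bar z=-z\}$. The orthogonal sum $\mathcal O^+\oplus\mathcal O^-$ has bounded index in $\mathcal O$, and both summands have covolume $\gg1$. So $\mathrm{disc}\,Y\ll|\mathrm{disc}\,\mathcal O|^{1/2}$. It also follows that $|\mathrm{disc}\,\mathcal O_i|\to\infty$.

*Split primes.* At a split prime, the idempotents of $\mathcal O\otimes\mathbb Z_p$ decompose $\mathbb Z_p^{2n}$ into lines that are paired by the symplectic form. So $T$ is diagonal in a symplectic $\mathbb Z_p$-basis.

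*Strictness.* Suppose (3) holds for infinitely many $i$. The Galois group acts on the roots through the full Weyl group, and the short roots do not form a closed subsystem. So $L$ has only long roots, and it centralizes $\gamma K_i^+\gamma^{-1}$.

The commutant of $L$ therefore lies between $\gamma K_i^+\gamma^{-1}$ and $\gamma K_i\gamma^{-1}$. Its maximal totally real subfield is $\gamma K_i^+\gamma^{-1}$, which is thus independent of $i$. As in the previous proof, $\mathrm{disc}\,\mathcal O_i^+$ takes finitely many values, a contradiction.

*Galois orbits.* The group $T(\mathbb A_f)$ acts, through a finite quotient, on isomorphism classes of pairs $(x,\iota)$ with $\iota:\mathcal O\cong\mathrm{End}(x)$. It acts by moving the lattice.

Let $E$ be the reflex field of such a pair, and let $r:\mathbb A_{E,f}^\times\to\mathbb A_{K,f}^\times$ be the reflex norm. By the main theorem of complex multiplication [M, Theorem 11.2], if $r(s)\in T(\mathbb A_f)$, then $r(s)\cdot(x,\iota)$ is a Galois conjugate of $(x,\iota)$. The polarization is respected because $N_{E/\mathbb Q}(s)=r(s)\overline{r(s)}=1$.

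If $p$ splits in $\mathcal O$, it splits completely in $E$. The restrictions of $r$ to the factors of $(E\otimes\mathbb Q_p)^\times$ are the cocharacters attached to the conjugates of the CM type. Since $K$ is Weyl, all $2^n$ types occur. The quotients of types differing at a single place generate the cocharacter lattice of $T$. Hence
$$T(\mathbb Q_p)\subseteq r\big((E\otimes\mathbb Q_p)^\times\big).$$

Let $\mathcal T$ be the group generated by these $T(\mathbb Q_p)$. We have shown that the Galois orbit of $(x,\iota)$ is a union of $\mathcal T$-orbits. For each of them, form the toral set from one of its points. The uniform measure on that orbit is the image of Haar measure on the closure of $\mathcal T$ in $T(\mathbb Q)\backslash T(\mathbb A)$, translated by $g_\infty$.

Theorem 1 applies to every choice of one such orbit for each $i$. So their averages equidistribute as well. Forgetting $\iota$ turns these averages into the uniform measures on the Galois orbits of the $x_i$. ∎

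## 8. The Chebyshev sieve and Theorem A

Let $\mathcal F(R)$ be one of the families in Theorem A, cut off at height or discriminant $R$. Each member has an associated ring: $\mathbb Z[t]/f(t^2)$, $\mathbb Z[t]/f$, or the maximal order. Its discriminant is $R^{O(1)}$.

Let $e$ be a prime, or a product of two distinct primes, with all prime factors greater than $2n$. There are constants $c,\sigma,\tau>0$ such that the proportion of $\mathcal F(R)$ in which every $p\mid e$ splits is
$$\prod_{p\mid e}\delta_p+O(e^\sigma R^{-\tau}),\qquad\delta_p\ge c.\tag{8}$$
For fields ordered by discriminant, this is [EPW, Theorems C, 4.1 and 5.1]; the cubic case is due to Taniguchi and Thorne.

For polynomials, the coefficients range over a weighted dilate of a bounded semialgebraic set with nonempty interior. By Davenport's lattice point lemma, each residue class mod $e$ has proportion $e^{-n}+O(1/R)$. This gives (8), with $\delta_p=\binom{(p-1)/2}{n}p^{-n}$ in case (1) and $\delta_p=\binom pn p^{-n}$ in case (2).

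*Richness.* Let $N_z$ count the split primes in $(2n,z]$, and put $\mathcal U_z=\sum_{2n<p\le z}\delta_p\gg z/\log z$. As in [EPW, Lemma 3.1], expanding the square and using (8) gives
$$\mathbb E\,(N_z-\mathcal U_z)^2\le \mathcal U_z+O(z^{2+2\sigma}R^{-\tau}).$$
For large $z\le(\log R)^{10}$, Chebyshev's inequality shows that $N_z<\sqrt z$ for a proportion $O(\log z/z)$ of the family.

Let $A$ be a large integer, and sum over the powers of two $z\ge2^A$ in this range. Outside a proportion $O(A2^{-A})$ of the family, the split primes satisfy
$$p_j\le\max(2^A,2j^2)\le(j+1)^A\qquad(j\le(\log R)^4).$$
So the members that are not $A$-rich have upper density $O(A2^{-A})$. Richness passes to larger orders in the same field.

*Subfields.* Fix a number field $F\ne\mathbb Q$, and choose $r$ large primes that do not split completely in $F$. None of them splits in a member whose field contains $F$. The same variance estimate, applied to these $r$ primes, shows that such members have upper density $O(1/r)$. So they have density zero.

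By Hermite's theorem, for every $D_0$, almost all members have no subfield $F\neq\mathbb Q$ with $|\mathrm{disc}\,F|\le D_0$.

*Galois groups.* For large $p$, each cycle type occurs as the Frobenius class for a proportion $\gg1$ of polynomials mod $p$. In case (1) the same holds for each signed cycle type; the sign records whether a root of the corresponding factor of $f$ is a square in the field it generates.

By the variance estimate, for almost all $f$ the Galois group meets every conjugacy class of $S_n$, respectively of $\{\pm1\}^n\rtimes S_n$. It is then the whole group. So almost all $f$ are irreducible, and in case (1) they give Weyl fields. A Weyl field has no proper CM subfield, so each $x_f$ is then a Weyl CM point.

*Conclusion.* Fix a continuous compactly supported test function and $\varepsilon>0$. By Theorems B and C, for each $A$ there is $D_0$ with the following property. If an order is $A$-rich and its field has no subfield $F\ne\mathbb Q$ with $|\mathrm{disc}\,F|\le D_0$, then every associated packet or Weyl Galois orbit has discrepancy less than $\varepsilon$ for this test function.

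The members admitting discrepancy at least $\varepsilon$ therefore have upper density $O(A2^{-A})$ for every $A$, hence density zero. Diagonalizing over $\varepsilon\to0$ and a countable dense set of test functions gives the density-one subset in Theorem A. ∎

## References

- **[BBR]** V. Blomer, F. Brumley, M. Radziwiłł, *Joint Linnik problems*, arXiv:2603.05609.
- **[BL]** J. Bourgain, E. Lindenstrauss, *Entropy of quantum limits*, Comm. Math. Phys. 233 (2003).
- **[D]** W. Duke, *Hyperbolic distribution problems and half-integral weight Maass forms*, Invent. Math. 92 (1988).
- **[EL]** M. Einsiedler, E. Lindenstrauss, *On measures invariant under tori on quotients of semisimple groups*, Ann. of Math. 181 (2015), 993–1031.
- **[ELMV1]** M. Einsiedler, E. Lindenstrauss, P. Michel, A. Venkatesh, *Distribution of periodic torus orbits on homogeneous spaces*, Duke Math. J. 148 (2009).
- **[ELMV2]** The same authors, *Distribution of periodic torus orbits and Duke's theorem for cubic fields*, Ann. of Math. 173 (2011).
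- **[EMM]** A. Eskin, G. Margulis, S. Mozes, *Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture*, Ann. of Math. 147 (1998).
- **[EPW]** J. Ellenberg, L. Pierce, M. M. Wood, *On ℓ-torsion in class groups of number fields*, Algebra Number Theory 11 (2017).
- **[EV]** J. Ellenberg, A. Venkatesh, *Reflection principles and bounds for class group torsion*, IMRN (2007).
- **[H]** *Equidistribution of toral packets on Hilbert–Kuga–Sato varieties*, arXiv:2612.11052.
- **[K1]** I. Khayutin, *Arithmetic of double torus quotients and the distribution of periodic torus orbits*, arXiv:1510.08481.
- **[K2]** I. Khayutin, *Joint equidistribution of CM points*, Ann. of Math. 189 (2019).
- **[L1]** E. Lindenstrauss, *Adelic dynamics and arithmetic quantum unique ergodicity*, Current Developments in Mathematics 2004.
- **[L2]** E. Lindenstrauss, *Recent progress on rigidity properties of higher rank diagonalizable actions and applications*, arXiv:2101.11114.
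- **[LTZ]** R. Lemke Oliver, J. Thorner, A. Zaman, *An approximate form of Artin's holomorphy conjecture and non-vanishing of Artin L-functions*, arXiv:2012.14422.
- **[M]** J. Milne, *Introduction to Shimura varieties*, Clay Math. Proc. 4 (2005).
- **[SV]** L. Silberman, A. Venkatesh, *Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras*, arXiv:1606.02267.
- **[T1]** J. Tsimerman, *The existence of an abelian variety over $\overline{\mathbb Q}$ isogenous to no Jacobian*, Ann. of Math. 176 (2012).
- **[T2]** J. Tsimerman, *The André–Oort conjecture for $\mathcal A_g$*, Ann. of Math. 187 (2018).
- **[V]** A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. 172 (2010).
- **[Z]** S.-W. Zhang, *Equidistribution of CM-points on quaternion Shimura varieties*, IMRN (2005).
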